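\documentclass[centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Om}{\mathbf{\Omega}}
\newcommand{\Omh}{\widehat{\mathbf{\Omega}}}
\newcommand{\Pt}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Fl}{\mathsf{sFlat}^0}
\newcommand{\Kb}{\overline{K}}
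\newcommand{\kb}{\overline{k}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The simplicial coalgebra of chains over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Raptis and Rivera compared reduced simplicial sets with connected simplicial cocommutative coalgebras over a perfect field. We carry out this comparison over $\Z$. The coalgebra $\Z[X]$, taken up to cobar quasi-isomorphisms of flat coalgebras, determines the homotopy type of $X$, with no finiteness assumption and no condition on the fundamental group. This proves the conjecture of Rivera, Wierstra and Zeinalian for flat coalgebras, and we show that the conjecture is false if non-flat coalgebras are admitted. We then compute the mapping spaces: maps $\Z[X]\to\Z[Y]$ correspond to maps from $X$ to the homotopy fixed points of the trivial action of $\Zh$ on $Y$. Thus integral chains are homotopically faithful but not full. They become full and faithful over an explicit Dedekind ring of algebraic numbers. The method also removes the perfectness hypothesis from the theorem over fields.
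\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
How much of a space can be read off from its chains and their diagonal? For a commutative ring $R$ and a simplicial set $X$, the diagonal makes $R[X]$ a simplicial cocommutative coalgebra. Goerss \cite{Go} proved that over an algebraically closed field $\F$ this coalgebra, up to quasi-isomorphism, is a full and faithful invariant of the Bousfield $\F$-localization of $X$. Rivera, Wierstra and Zeinalian \cite{RWZ} brought in the fundamental group by using \emph{$\Om$-quasi-isomorphisms}, the maps that become quasi-isomorphisms under the cobar construction $\Om$. Raptis and Rivera \cite{RR} added a localized variant $\Omh$ and treated the three notions together. Their main theorem \cite[Theorem 3]{RR} identifies the derived unit of $\F[-]$, for a perfect field $\F$, with the map into the homotopy fixed points of the absolute Galois group.

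Chains over a field see only a localization of a space, and the integral case is named as a goal in \cite{RR}. The basic question is the conjecture of \cite{RWZ}: two reduced Kan complexes should be homotopy equivalent exactly when their integral chains are joined by a zigzag of $\Om$-quasi-isomorphisms. It is proved there when the universal covers have finite type and the coalgebras in the zigzag are projective over $\Z$. The stronger statement that one would hope for is that $\Z[-]$ is homotopically full and faithful. We decide both questions.

\smallskip

There are several integral results for other algebraic structures. Mandell \cite{Ma} showed that $E_\infty$-cochains are faithful, but not full, on nilpotent spaces of finite type; see To\"en \cite{To} for cosimplicial rings. Our use of the arithmetic square follows Mandell's strategy, and free loop spaces account for the failure of fullness in his work as they do here. Full and faithful integral models were given by Blomquist and Harper \cite{BH} for simply connected spaces, and by Yuan \cite{Yu}, Horel \cite{Ho} and Antieau \cite{An} under finiteness and nilpotence hypotheses. Bachmann and Burklund \cite{BB} removed the finiteness hypothesis from the $p$-adic $E_\infty$ theory of nilpotent spaces.

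The proofs in \cite{Go,RR} use that the span of the group-like elements is a natural retract of a coalgebra over an algebraically closed field. This fails over $\Z$. The coalgebra
\begin{equation}\label{eq:example}
\Z g\oplus\Z y,\qquad \Delta g=g\otimes g,\qquad \Delta y=g\otimes y+y\otimes g+p\,y\otimes y,
\end{equation}
has the two group-like elements $g$ and $g+py$, and they span a subgroup of index $p$. The work closest to ours is a preprint of Stelzer \cite{St}, which states that the $\Z$-local homotopy category embeds fully faithfully into that of \emph{pointed} flat simplicial coalgebras up to quasi-isomorphism. The example \eqref{eq:example} is pointed in his sense, so the splitting \cite[Theorem 1.2]{St} on which that proof rests appears to need a further hypothesis. Nothing below depends on \cite{St}.

Our approach is to record such collisions of group-like elements. A flat coalgebra has a Galois set of points over $\overline{\Q}$ and one over each $\overline{\F}_p$, and these are linked by surjective specialization maps. Conversely, every such system comes from a canonical flat coalgebra, and every flat coalgebra maps naturally to the one built from its points. This map takes the place of the retraction.

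\subsection{Summary of results}
Let $\Fl_R$ be the category of connected simplicial cocommutative $R$-coalgebras that are degreewise flat. We first prove the conjecture of \cite{RWZ} in this category.

\begin{introthm}[see Subsection \ref{sec:flat}]\label{thm1}
There is a functor $\Phi$ from $\Fl_\Z$ to pointed spaces which sends $\Om$- and $\Omh$-quasi-isomorphisms to weak homotopy equivalences, together with a natural weak homotopy equivalence $X\to\Phi(\Z[X])$. Reduced simplicial sets $X$ and $Y$ are weakly homotopy equivalent if and only if $\Z[X]$ and $\Z[Y]$ are joined in $\Fl_\Z$ by a zigzag of
\begin{enumerate}
\item $\Om$-quasi-isomorphisms, when $X$ and $Y$ are Kan complexes;
\item $\Omh$-quasi-isomorphisms, when $X$ and $Y$ are arbitrary;
\item quasi-isomorphisms, when $X$ and $Y$ are nilpotent.
\end{enumerate}
\end{introthm}

As worded in \cite{RWZ}, the conjecture puts no flatness condition on the intermediate coalgebras. In that form it is false.

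\begin{introthm}[see Subsection \ref{sec:nonflat}]\label{thm2}
There are a connected simplicial cocommutative $\Z$-coalgebra $E$ and uncountably many pairwise inequivalent, simply connected, reduced Kan complexes $X$ of finite type, each with a map $\Z[X]\to E$ that is an $\Om$- and an $\Omh$-quasi-isomorphism.
\end{introthm}

Our main result is the integral form of \cite[Theorem 3]{RR}. Mapping spaces are those of the $\infty$-categorical localization. We write $Y^{h\Zh}$ for the continuous homotopy fixed points of the trivial action of the profinite group $\Zh$ on $Y$.

\begin{introthm}[see Subsection \ref{sec:main}]\label{thm3}
Let $X$ and $Y$ be reduced Kan complexes. In the localization of $\Fl_\Z$ at either the $\Om$- or the $\Omh$-quasi-isomorphisms, there is a natural equivalence
\[
\Map(\Z[X],\Z[Y])\simeq\Map_*(X,Y^{h\Zh}),
\]
under which $\Z[-]$ corresponds to the canonical map $Y\to Y^{h\Zh}$. If $Y$ is simply connected, the same holds for the localization at the quasi-isomorphisms.
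\end{introthm}

For example, with Kan models of the spheres and $n\geq1$, the homotopy classes of maps $\Z[S^n]\to\Z[S^{n+2}]$ form the group $\Q/\Z$ (see Proposition \ref{prop:Zhat}). So $\Z[-]$ is faithful but not full. The extra maps come from the Frobenius automorphisms of the fields $\overline{\F}_p$, and they can be removed in two ways.

\begin{introthm}[see Subsection \ref{sec:main}]\label{thm4}
Let $R$ and $\C$ be one of the following.
\begin{enumerate}
\item $R$ is the ring of elements of $\Q(\zeta_\ell:\ell\text{ prime})$ that are integral at one chosen place above each prime number, and $\C=\Fl_R$.
\item $R=\Z$, and $\C\subset\Fl_\Z$ is the full subcategory of those $C$ for which all simple subcoalgebras of each $C_n\otimes\Q$ are one-dimensional.
\end{enumerate}
Then $R[-]$ is a homotopically full and faithful functor from reduced Kan complexes, up to homotopy equivalence, to $\C$, up to $\Om$- or $\Omh$-quasi-isomorphism. On simply connected complexes this also holds for quasi-isomorphisms.
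\end{introthm}

This gives full and faithful coalgebra models for all pointed connected homotopy types. Finally, the same method applies to imperfect fields.

\begin{introthm}[see Subsection \ref{sec:fields}]\label{thm5}
Let $\F$ be any field and $G=\Gal(\F^{\mathrm{sep}}/\F)$. For each of the three Quillen adjunctions $\F[-]\dashv\Pt$ of \cite{RR}, the derived unit is the canonical map $X\to(\delta X)^{hG}$. Here $\delta X$ carries the trivial action, and a map of reduced simplicial discrete $G$-sets is a weak equivalence when its underlying map is one in the model structure at hand. In particular, $\F[-]$ is homotopically full and faithful when $\F$ is separably closed.
\end{introthm}

Two integral questions are left open. We do not treat quasi-isomorphisms beyond the nilpotent or simply connected cases stated above, and we do not treat $\Om$-quasi-isomorphisms for simplicial sets that are not Kan complexes.

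\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the results that we quote and proves that taking points respects the three notions of weak equivalence. Section \ref{sec:points} is algebraic: it relates flat coalgebras to their systems of points. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec:conj}. In Section \ref{sec:comparison} we embed the homotopy theory of systems of points into that of coalgebras, and we prove Theorem \ref{thm5}. Section \ref{sec:maps} contains the computation that gives Theorems \ref{thm3} and \ref{thm4}.

\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and recall what we need from \cite{RR}. Ground rings are integral domains, and coalgebras are counital, coassociative and cocommutative. A simplicial $R$-coalgebra $C$ is \emph{connected} if $C_0=R$. Limits and fibers of spaces are homotopy limits and homotopy fibers, and $S^\circ$ is the base point component of a pointed space $S$.

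\subsection{Points of coalgebras}\label{sec:alg}
A \emph{point} (or group-like element) of a coalgebra $C$ is an element $g$ with $\Delta g=g\otimes g$ and $\epsilon g=1$. We denote the set of points by $\Pt(C)$.

Over an algebraically closed field $k$, the coalgebra $C$ is the direct sum of its irreducible components $C^g$, one for each point $g$, and the dual algebra of each $C^g$ is local. This decomposition is natural and is preserved by field extension \cite[Chapter VIII]{Sw}. Let $e_g\colon C\to k$ be the counit on $C^g$ and zero on the other components. The idempotents of the dual algebra $C^*$ are the sums $\sum_{g\in S}e_g$ with $S\subseteq\Pt(C)$. The map
\begin{equation}\label{eq:r}
r\colon C\to k[\Pt(C)],\qquad r(c)=\sum_g e_g(c)\,g,
\end{equation}
is a natural retraction of coalgebras.

\subsection{Fiberwise localization}
A map of pointed connected spaces is a \emph{$\pi_1$-$R$-equivalence} if it is an isomorphism on $\pi_1$ and on the $R$-homology of universal covers. For a field, this depends only on the characteristic. These maps are the weak equivalences of a combinatorial model structure on reduced simplicial sets \cite[Theorem 7.1.1]{RR}. We write $S\to S_\Q$ and $S\to S^\wedge_p$ for functorial fibrant replacements when $R=\Q$ and $R=\F_p$. They preserve $\pi_1$, and they rationalize or $p$-complete the universal cover \cite[Lemma 7.2.2]{RR}.

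Let $T(S)$ be the fiber of $S\to S_\Q$. It is connected, $\pi_1T(S)=\pi_2S\otimes\Q/\Z$, and for $n\geq2$ there are exact sequences
\begin{equation}\label{eq:T}
0\to\pi_{n+1}S\otimes\Q/\Z\to\pi_nT(S)\to\tors\pi_nS\to0.
\end{equation}
In particular, all homotopy groups of $T(S)$ are torsion abelian groups.

\begin{theorem}[{\cite[Theorem 7.2.1]{RR}}]\label{thm:fracture}
Let $S$ be a pointed connected space and $\widehat S=\prod_pS^\wedge_p$. Then $S\to S_\Q\times_{\widehat S_\Q}\widehat S$ is a weak homotopy equivalence.
\end{theorem}

For nilpotent $S$, the same holds with the Bousfield localizations at rational and mod $p$ homology in place of the fiberwise ones \cite{DDK}.

\subsection{Three notions of weak equivalence}\label{sec:three}
For a connected simplicial $R$-coalgebra $C$, let $\Om(C)$ be the cobar construction on its normalized chains. The algebra $H_0\Om(C)$ is a bialgebra, naturally in $C$ and compatibly with extension of scalars \cite[Subsection 2.8]{RR}. Let $P_C$ be the set of $0$-cycles representing its points. Fix a trivial cofibration of reduced simplicial sets $S^1\to\mathbb S^1$ such that the homotopy category of $\mathbb S^1$ is a group. Then $\Omh(C)$ is the pushout of dg algebras
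\begin{equation}\label{eq:Omh}
\Om(C)\longleftarrow R\langle P_C\rangle\longrightarrow\Om\big(R[\textstyle\bigvee_{P_C}\mathbb S^1]\big);
\end{equation}
see \cite[Definition 4.3.2]{RR}. A map $f$ is an \emph{$\Om$-} or \emph{$\Omh$-quasi-isomorphism} if $\Om(f)$ or $\Omh(f)$, respectively, is a quasi-isomorphism. A map $f$ of reduced simplicial sets is a \emph{categorical $R$-equivalence} if $R[f]$ is an $\Om$-quasi-isomorphism.

If $C$ is flat, then $\Om(C)$ and $\Omh(C)$ are complexes of flat modules, and $\Omh(C)$ is the derived localization of $\Om(C)$ at the points of $H_0\Om(C)$ \cite[Remark 4.2.2]{RR}. Recall that, in the homotopy category of dg algebras, maps out of a derived localization of $B$ correspond bijectively to the maps out of $B$ that invert the given classes \cite[Section 3]{BCL}. It follows that every $\Om$-quasi-isomorphism in $\Fl_R$ is an $\Omh$-quasi-isomorphism.

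\begin{theorem}[{\cite[Remark 5.2.5, Proposition 5.3.2, Theorem 5.3.4]{RR}}]\label{thm:detect}
A map $f$ of reduced simplicial sets is a $\pi_1$-$R$-equivalence if and only if $R[f]$ is an $\Omh$-quasi-isomorphism. For a map between Kan complexes, one may replace $\Omh$ by $\Om$. Moreover, $H_0\Omh(R[X])\cong R[\pi_1X]$.
\end{theorem}

The set $P_C$ can grow under extension of scalars, so the second case of the next lemma needs an argument.

\begin{lemma}\label{lem:points}
Let $R\to k$ be a homomorphism to an algebraically closed field, and let $f$ be a map in $\Fl_R$. If $f$ is an $\Om$-quasi-isomorphism, an $\Omh$-quasi-isomorphism or a quasi-isomorphism, then $\Pt(f\otimes k)$ is a categorical $k$-equivalence, a $\pi_1$-$k$-equivalence or a $k$-homology equivalence, respectively.
\end{lemma}

\begin{proof}
Quasi-isomorphisms between non-negatively graded complexes of flat modules are preserved by $-\otimes k$. The first and third cases follow, because $k[\Pt(f\otimes k)]$ is a retract of $f\otimes k$ by \eqref{eq:r}.

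For the second case, let $C\in\Fl_R$ and $X=\Pt(C\otimes k)$. By \eqref{eq:Omh}, the dg algebra $\Omh(C)\otimes k$ is the derived localization of $\Om(C\otimes k)$ at the image of $P_C$. Its $H_0$ is obtained from a bialgebra by inverting points, so it is again a bialgebra, naturally in $C$. Let $B(C)$ be the derived localization of $\Omh(C)\otimes k$ at all points of this bialgebra. If $f$ is an $\Omh$-quasi-isomorphism, then $\Omh(f)\otimes k$ is a quasi-isomorphism and a bijection on these points. Hence $B(f)$ is invertible in the homotopy category.

Bialgebra maps preserve points, and every point of $k[\pi_1X]$ is invertible. By the universal property, the maps $k[X]\to C\otimes k\to k[X]$ therefore induce maps
\[
\Omh(k[X])\to B(C)\to\Omh(k[X])
\]
in the homotopy category. By uniqueness, they are natural in $C$ and their composite is the identity. So $\Omh(k[\Pt(f\otimes k)])$ is a retract of $B(f)$, and Theorem \ref{thm:detect} applies.
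\end{proof}

\subsection{Two formal lemmas}
We write $\C[\W^{-1}]$ for the $\infty$-categorical localization, formed in a larger universe if necessary. A functor that preserves weak equivalences is \emph{homotopically full and faithful} if it induces a fully faithful functor on localizations.

\begin{lemma}\label{lem:formal}
Let $M\colon\K\to\C$ and $\Pi\colon\C\to\K$ preserve weak equivalences. Suppose that there are a natural weak equivalence $\mathrm{id}\to\Pi M$ and a natural transformation $\mathrm{id}\to M\Pi$ that is a weak equivalence at every object $M(A)$. Then $M$ is homotopically full and faithful.
\end{lemma}

\begin{proof}
The two functors induce mutually inverse equivalences between $\K[\W^{-1}]$ and the full subcategory of $\C[\W^{-1}]$ spanned by the objects $M(A)$.
\end{proof}

An object $N$ of an $\infty$-category $\E$ is \emph{$\W$-local} if $\Map(-,N)$ inverts the maps in $\W$.

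\begin{lemma}\label{lem:local}
If $N$ is $\W$-local, then $\Map_\E(A,N)\to\Map_{\E[\W^{-1}]}(A,N)$ is an equivalence for all $A$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the localization functor. Restriction of presheaves $\gamma^*$ is fully faithful, and its image consists of the presheaves that invert $\W$. So the unit $\Map(-,N)\to\gamma^*\gamma_!\Map(-,N)=\Map(\gamma-,\gamma N)$ is an equivalence.
\end{proof}

\section{The points of a flat coalgebra}\label{sec:points}

In this section we attach to a flat coalgebra its system of geometric points, and we construct a functor in the opposite direction.

\subsection{Arithmetic rings and arithmetic sets}

\begin{definition}
An \emph{arithmetic ring} is a Dedekind domain $R$ of characteristic zero whose maximal ideals $\m_p$ are indexed by the prime numbers, in such a way that $k_p=R/\m_p$ is algebraic over $\F_p$.
\end{definition}

\begin{example}\label{ex:ring}
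Besides $\Z$, the ring $R$ of Theorem \ref{thm4}(1) is arithmetic, and all its residue fields $k_p$ are algebraically closed. To see this, let $v_p$ be the chosen valuation of $K=\Q(\zeta_\ell:\ell\text{ prime})$ above $p$. It has ramification index $p-1$, so it is discrete. By Zsigmondy's theorem \cite{Zs}, for every $n>6$ there is a prime $\ell$ modulo which $p$ has order $n$. Hence the residue field of $v_p$ is $\overline{\F}_p$.

A nonzero element of $K$ is a unit at almost all $v_p$, so $R$ is a Krull domain with fraction field $K$. Every element of $R$ is a root of a primitive integer polynomial. Hence every nonzero prime ideal contains some $p$, and its quotient is algebraic over $\F_p$ and therefore a field. So $R$ is Dedekind. Its localizations at maximal ideals are among the valuation rings of the $v_p$, and all of these occur because no $p$ is a unit.
\end{example}

Fix an arithmetic ring $R$ with fraction field $K$, and put $G=\Gal(\Kb/K)$. For each $p$, choose a valuation ring $\OO_p\subset\Kb$ above $\m_p$. Its residue field is an algebraic closure $\kb_p$ of $k_p$. Let $I_p\subseteq D_p\subseteq G$ be its inertia and decomposition groups, so that $G_p=D_p/I_p$ is $\Gal(\kb_p/k_p)$.

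When $p$ is fixed, $\varpi$ denotes a uniformizer of $R_{\m_p}$. The henselization and strict henselization of $R_{\m_p}$ are $R^h=\OO_p^{D_p}$ and $R^{sh}=\OO_p^{I_p}$. They are discrete valuation rings with uniformizer $\varpi$ and residue fields $k_p$ and $\kb_p$.

\begin{definition}
An \emph{arithmetic set} $A$ consists of a discrete $G$-set $A_\eta$ and, for each $p$, a discrete $G_p$-set $A_p$ and a $D_p$-equivariant map $s_p\colon A_\eta\to A_p$. The sets $A_\eta$ and $A_p$ are its \emph{stalks}. We call $A$ \emph{surjective} if every $s_p$ is onto. For a set $S$, the \emph{constant} arithmetic set $cS$ has all stalks equal to $S$, trivial actions, and $s_p=\mathrm{id}$.
\end{definition}

\subsection{Specialization}
A version of the following lemma appears in \cite[Section 5]{St}.

\begin{lemma}\label{lem:integral}
Let $V$ be a discrete valuation ring with fraction field $L$, and let $C$ be a flat $V$-coalgebra. Then $\Pt(C)=\Pt(C\otimes L)$.
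\end{lemma}

\begin{proof}
Let $g\in\Pt(C\otimes L)$. The module $\{a\in L: ag\in C\}$ is nonzero, and applying the counit shows that it lies in $V$. Let $a$ generate it. Then $x=ag$ is nonzero modulo the maximal ideal, and hence so is $x\otimes x$. Since $C\otimes C$ is torsion-free, we have $x\otimes x=a\Delta x$. Thus $a$ is a unit.
\end{proof}

Let $C$ be a flat $R$-coalgebra. A point of $C\otimes\Kb$ is defined over a finite extension $L$ of $K$, and $\OO_p\cap L$ is a discrete valuation ring. By Lemma \ref{lem:integral}, the point lies in $C\otimes\OO_p$, so it can be reduced to a point of $C\otimes\kb_p$. With these reduction maps as the $s_p$, we obtain an arithmetic set $\Pi C$, natural in $C$, with stalks
\[
(\Pi C)_\eta=\Pt(C\otimes\Kb),\qquad(\Pi C)_p=\Pt(C\otimes\kb_p).
\]
Note that $\Pi(R[S])=cS$.

\begin{proposition}\label{prop:idempotent}
The arithmetic set $\Pi C$ is surjective. Moreover, for every $x\in C$ and $z\in(\Pi C)_p$, the element $\sum_{s_p(g)=z}e_g(x)$ of $\Kb$ lies in $\OO_p$.
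\end{proposition}

\begin{proof}
Let $V$ be the completion of $R^{sh}$. The module $C\otimes V/\varpi^n$ is flat over an Artinian local ring, hence free. So the transition maps in the tower of commutative algebras $\Hom_R(C,V/\varpi^n)$ are surjective, and their kernels have square zero. The idempotent $e_z\in\Hom_R(C,\kb_p)$ therefore lifts to an idempotent $e\in\Hom_R(C,V)$.

Let $L$ be an algebraic closure of the fraction field of $V$, and embed $\Kb$ into $L$ over $R^{sh}$. Since $R^{sh}$ is henselian, the valuation ring of $L$ meets $\Kb$ in $\OO_p$. Extend $e$ linearly to $C\otimes L$. By Subsection \ref{sec:alg}, we have $e=\sum_{g\in S}e_g$, where $S$ is the set of $g\in(\Pi C)_\eta$ with $e(g)=1$. Each point $g$ lies in $C\otimes\OO_p$, so the value $e(g)\in\{0,1\}$ reduces to $e_z(s_p(g))$. Hence $S=s_p^{-1}(z)$. This set is not empty because $e\neq0$. The sum in the statement equals $e(x)\in V$, so it lies in $\OO_p$.
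\end{proof}

\subsection{The coalgebra of an arithmetic set}
Let $A$ be a surjective arithmetic set. Using the diagonal actions, put
\[
M_\eta=\Kb[A_\eta]^G,\qquad L_p=\OO_p[A_p]^{D_p}=R^{sh}[A_p]^{G_p}.
\]
By Galois descent, $M_\eta$ is a $K$-coalgebra with $M_\eta\otimes_K\Kb=\Kb[A_\eta]$. By descent along finite \'etale Galois extensions of $R^h$, applied to each orbit, $L_p$ is an $R^h$-coalgebra, free as a module, with $L_p\otimes_{R^h}R^{sh}=R^{sh}[A_p]$. The map $s_p$ induces a map $\rho_p\colon M_\eta\to L_p[1/\varpi]$ compatible with coproducts and counits. Define
\[
M(A)=\{x\in M_\eta:\rho_p(x)\in L_p\text{ for all }p\}.
\]

\begin{theorem}\label{thm:M}
The module $M(A)$ is a flat $R$-coalgebra, and $M(cS)=R[S]$. There are natural isomorphisms of coalgebras
\[
M(A)\otimes\Kb\cong\Kb[A_\eta],\qquad M(A)\otimes\kb_p\cong\kb_p[A_p],
\]
which identify $\Pi M(A)$ with $A$. For flat $C$ there is a natural map of coalgebras $u\colon C\to M\Pi(C)$, and it is the identity when $C=M(A)$.
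\end{theorem}

\begin{proof}
Write $M=M(A)$. It is torsion-free, hence flat. Let $x\in M_\eta$. For each prime $q$, the ideal $\{t\in R:\rho_q(tx)\in L_q\}$ is a power of $\m_q$. It equals $R$ for almost all $q$, because the coefficients of $x$ become integral over $R$ after multiplication by a single nonzero element. It follows that $M\otimes K=M_\eta$ and $M_{\m_p}=\rho_p^{-1}(L_p)$.

Fix $p$, and let $K^h$ be the fraction field of $R^h$. The map $M_\eta\otimes_KK^h\to L_p[1/\varpi]$ is onto, since over $\Kb$ it becomes the surjection $\Kb[s_p]$. As $K$ is $\varpi$-adically dense in $K^h$, we obtain an isomorphism
\[
M_\eta/M_{\m_p}\xrightarrow{\ \cong\ }L_p[1/\varpi]/L_p.
\]
Passing to the elements killed by $\varpi$ gives
\begin{equation}\label{eq:modp}
M\otimes k_p\cong L_p/\varpi L_p.
\end{equation}

By \eqref{eq:modp}, the map of torsion-free modules $(M\otimes M)_{\m_p}\to L_p\otimes_{R^h}L_p$ is injective modulo $\varpi$. So an element of $M_\eta\otimes M_\eta$ whose image lies in $L_p\otimes_{R^h} L_p$ belongs to $(M\otimes M)_{\m_p}$. For $x\in M$ this applies to $\Delta x$ at every $p$, whence $\Delta x\in M\otimes M$. Likewise $\epsilon x\in K\cap R^h=R_{\m_p}$ for every $p$, so $\epsilon x\in R$. Thus $M$ is a coalgebra.

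The map $\rho_p$ extends to a $D_p$-equivariant map of coalgebras $M\otimes\OO_p\to\OO_p[A_p]$. Over $\Kb$ it is $\Kb[s_p]$, and over $\kb_p$ it is an isomorphism by \eqref{eq:modp}. This gives the two isomorphisms and shows that $\Pi M(A)=A$. The equality $M(cS)=R[S]$ is immediate from the definition.

Finally, let $C$ be flat. The retraction \eqref{eq:r} of $C\otimes\Kb$ is $G$-equivariant, so it maps $C$ into $\Kb[(\Pi C)_\eta]^G$. By Proposition \ref{prop:idempotent}, it maps $C$ into $M\Pi(C)$. This defines $u$. It is a coalgebra map, and the identity for $C=M(A)$, because both statements can be checked over $\Kb$.
\end{proof}

For the coalgebra \eqref{eq:example}, the map $u$ is the inclusion into $\Z g\oplus\Z[1/p]\,y$. In particular, $M(A)$ need not be projective. From now on we apply $\Pi$ and $M$ degreewise to simplicial objects. They exchange connected coalgebras and reduced arithmetic sets.

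\section{The conjecture of Rivera, Wierstra and Zeinalian}\label{sec:conj}

In this section we take $R=\Z$ and prove Theorems \ref{thm1} and \ref{thm2}. From Section \ref{sec:points} we need only the specialization maps.

\subsection{Flat coalgebras}\label{sec:flat}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $C\in\Fl_\Z$ and $A=\Pi C$, and put $\widehat A=\prod_p(A_p)^\wedge_p$. The maps $s_p$ give a natural map $A_\eta\to\widehat A$. We apply $(-)_\Q$ to it and define
\[
\Phi(C)=(A_\eta)_\Q\times_{\widehat A_\Q}\widehat A.
\]
Let $f$ be an $\Omh$-quasi-isomorphism; this includes the case of an $\Om$-quasi-isomorphism. By Lemma \ref{lem:points}, $(\Pi f)_\eta$ is a $\pi_1$-$\Q$-equivalence and each $(\Pi f)_p$ is a $\pi_1$-$\F_p$-equivalence. So $f$ induces weak homotopy equivalences on $(A_\eta)_\Q$, on $\widehat A$ and on $\widehat A_\Q$, and therefore on $\Phi$. Since $\Pi(\Z[X])=cX$, Theorem \ref{thm:fracture} gives the natural weak homotopy equivalence $X\to\Phi(\Z[X])$.

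This proves the ``if'' parts of (1) and (2). For (3), define $\Phi$ by the same formula with the Bousfield homology localizations. This functor inverts quasi-isomorphisms by Lemma \ref{lem:points}, and it recovers nilpotent spaces by the arithmetic square of \cite{DDK}.

Conversely, weakly homotopy equivalent reduced simplicial sets are joined by a zigzag of weak homotopy equivalences between reduced simplicial sets. For Kan complexes a single map suffices. Theorem \ref{thm:detect} gives the ``only if'' parts of (1) and (2), and that of (3) is clear.
\end{proof}

\subsection{Non-flat coalgebras}\label{sec:nonflat}
The counterexample uses that the tensor product of a divisible group with a torsion group is zero. Divisible torsion can therefore be added to a rational coalgebra so as to change only the linear part of its cobar construction.

\begin{proof}[Proof of Theorem \ref{thm2}]
For an abelian group $\Lambda$, let $K(\Lambda,n)$ be the simplicial abelian group whose normalized complex is $\Lambda$ in degree $n$. Put $B=K(\Z,4)$, and let $\iota\in B_4=\Z$ be the generator. Let $V_\Q$ be the kernel of the counit of $\Q[B]$. It has the basis $[b]-[0]$ for $b\neq0$, and sending this element to $b$ defines a map
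\[
V_\Q\to K(\Q,4)\to K(\Q/\Z,4).
\]
Let $D$ be the simplicial abelian group whose normalized complex is $\Q/\Z\xrightarrow{\mathrm{id}}\Q/\Z$ in degrees $4$ and $3$. Let $V$ be the strict pullback of $V_\Q\to K(\Q/\Z,4)\leftarrow D$. There is an exact sequence
\[
0\to K(\Q/\Z,3)\to V\to V_\Q\to0.
\]
Each $V_n$ is divisible, with torsion subgroup $K(\Q/\Z,3)_n$. Hence $V^{\otimes k}=V_\Q^{\otimes k}$ for $k\geq2$. The reduced coproduct of $\Q[B]$ thus defines a coassociative and cocommutative map
\[
\overline\Delta\colon V\to V_\Q\to V_\Q\otimes V_\Q=V\otimes V.
\]
Let $E=\Z\oplus V$, with $\Delta1=1\otimes1$ and $\Delta v=v\otimes1+1\otimes v+\overline\Delta v$. This is a connected simplicial coalgebra. Integral elements of $V_\Q$ vanish in $K(\Q/\Z,4)$, so $x\mapsto(x,0)$ defines a map of coalgebras $\Z[B]\to E$.

The normalized complex of $V$ is that of $V_\Q$ with $\Q/\Z$ adjoined in degree $3$, and the two complexes have the same $k$-th tensor power for $k\geq2$. Writing $\overline\Om$ for augmentation ideals, we get an exact sequence of complexes
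\[
0\to\Q/\Z[2]\to\overline\Om(E)\to\overline\Om(\Q[B])\to0.
\]
By Adams' theorem (see \cite[Theorem 2.7.2]{RR}), the last term computes the reduced rational homology of $K(\Z,3)$. This is $\Q$ in degree $3$, generated by $s^{-1}\iota$. By the definition of $V$, the connecting map is, up to sign, the projection $\Q\to\Q/\Z$. So the homology of $\overline\Om(E)$ is $\Z$ in degree $3$, and $H_3\Om(\Z[B])\to H_3\Om(E)$ is an isomorphism.

Rector \cite{Re} constructed uncountably many homotopy types of connected spaces $X$ with $\Omega X\simeq S^3$. They are $3$-connected and of finite type. Represent each by a minimal Kan complex, and choose a map $X\to B$ that is an isomorphism on $\pi_4$. By Adams' theorem, the homology of $\overline\Om(\Z[X])$ is $\Z$ in degree $3$, and it maps isomorphically to $H_3\Om(\Z[B])$. Hence $\Z[X]\to\Z[B]\to E$ is an $\Om$-quasi-isomorphism.

For $C=\Z[X]$ and for $C=E$ we have $\Om(C)_0=\Z$ and $P_C=\{1\}$. By \eqref{eq:Omh}, $\Omh(C)$ is then the coproduct of the augmented dg algebras $\Om(C)$ and $\Omh(\Z)=\Om(\Z[\mathbb S^1/S^1])$. As a complex, it is the direct sum of the alternating tensor products of their augmentation ideals. The augmentation ideal of $\Omh(\Z)$ is an acyclic complex of free abelian groups, hence contractible. So $\Om(C)\to\Omh(C)$ is a quasi-isomorphism, and our map is also an $\Omh$-quasi-isomorphism.
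\end{proof}

\section{Comparison between arithmetic sets and coalgebras}\label{sec:comparison}

In this section we show that $M$ is homotopically full and faithful over every arithmetic ring. This is the counterpart of \cite[Theorem 8.3.4]{RR}.

\subsection{The homotopy theory of arithmetic sets}
For an open subgroup $U\subseteq G$, let $h_U$ be the arithmetic set with stalks $G/U$ and $I_p\backslash G/U$, and with the projections as the $s_p$. For an open subgroup $V\subseteq G_p$, let $h_{p,V}$ have the stalk $G_p/V$ at $p$ and all other stalks empty. Then
\[
\Hom(h_U,A)=A_\eta^U,\qquad\Hom(h_{p,V},A)=A_p^V.
\]
So these objects generate the category of arithmetic sets. Colimits and finite limits are computed stalkwise. By Giraud's theorem the category is a topos, and the stalks form a conservative family of points.

Simplicial arithmetic sets therefore carry Joyal's simplicial model structure, with the monomorphisms as cofibrations and the stalkwise weak homotopy equivalences as weak equivalences (see \cite{Ja}). Let $\T$ be the $\infty$-topos that it presents. The stalk functors on $\T$ preserve colimits and finite limits, and
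\begin{equation}\label{eq:stalks}
A_\eta\simeq\colim_U\Map(h_U,A),\qquad A_p\simeq\colim_V\Map(h_{p,V},A).
\end{equation}
The object $h_G$ is terminal, and $\Gamma=\Map(h_G,-)$ is right adjoint to $c$.

Call a pointed simplicial arithmetic set \emph{admissible} if its stalks are connected and every $\pi_1(s_p)$ is onto. Let $\E\subset\T_*$ be the full subcategory of admissible objects. Let $\K$ be the ordinary category of reduced, degreewise surjective simplicial arithmetic sets whose stalks are Kan complexes. The objects of $\K$ are admissible, and so is $\Pi C$ for $C\in\Fl_R$, by Proposition \ref{prop:idempotent}.

\begin{lemma}\label{lem:sharp}
For admissible $A$ there are natural stalkwise equivalences $A\to A^f\leftarrow A^\sharp$ with $A^\sharp\in\K$. If $A$ is reduced, the first map factors naturally through $A^\sharp$. The localization of $\K$ at the stalkwise equivalences is $\E$.
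\end{lemma}

\begin{proof}
Let $A^f$ be a functorial fibrant replacement. Its stalks are filtered colimits of Kan complexes, hence Kan complexes. Let $A^\sharp\subseteq A^f$ consist of the simplices all of whose vertices are the base point. Its stalks are reduced Kan complexes, and the inclusion is a stalkwise equivalence. If $A$ is reduced, it maps into $A^\sharp$.

We show that $A^\sharp$ is surjective. For $U\subseteq G$ open, let $V$ be the image of $U\cap D_p$ in $G_p$. The orbit of the identity double coset gives a monomorphism $h_{p,V}\to h_U$, so $(A^f_\eta)^U\to(A^f_p)^V$ is a Kan fibration. In the colimit over $U$, we find that $s_p\colon A^f_\eta\to A^f_p$ is a Kan fibration. It is onto on $\pi_1$, so every $1$-simplex of $A^\sharp_p$ lifts to $A^\sharp_\eta$. Given an $n$-simplex of $A^\sharp_p$, lift the edges of its spine in this way. The lift extends over $\Delta^n$, because the inclusion of the spine is anodyne.

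It follows that $\K$ and the category of admissible objects have the same localization. Admissibility is invariant under stalkwise equivalence. By the description of mapping spaces through three-arrow zigzags \cite{DK}, that localization is a full subcategory of $\T_*$, namely $\E$.
\end{proof}

\subsection{The embedding theorem}\label{sec:embedding}
We use two classes of maps between pointed objects with connected stalks.
\begin{itemize}
\item $\W_\pi$ consists of the $f$ for which $f_\eta$ is a $\pi_1$-$\Q$-equivalence and each $f_p$ is a $\pi_1$-$\F_p$-equivalence.
\item $\W_h$ consists of the $f$ for which $f_\eta$ is a $\Q$-homology equivalence and each $f_p$ is an $\F_p$-homology equivalence.
\end{itemize}

\begin{theorem}\label{thm:embedding}
For every arithmetic ring $R$, the functor $M\colon\K\to\Fl_R$ induces fully faithful functors from $\E[\W_\pi^{-1}]$ to the localizations of $\Fl_R$ at the $\Om$- and at the $\Omh$-quasi-isomorphisms. It also induces a fully faithful functor from $\E[\W_h^{-1}]$ to the localization at the quasi-isomorphisms.
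\end{theorem}

\begin{proof}
Since $R$ is Dedekind, a map between complexes of flat $R$-modules is a quasi-isomorphism as soon as it becomes one over $\Kb$ and over every $\kb_p$. By Theorems \ref{thm:M} and \ref{thm:detect}, $M$ therefore sends the maps of $\K$ that lie in $\W_\pi$ to $\Om$-quasi-isomorphisms. These are also $\Omh$-quasi-isomorphisms. In the same way, it sends the maps in $\W_h$ to quasi-isomorphisms.

In the other direction, $C\mapsto(\Pi C)^\sharp$ preserves weak equivalences in all three cases, by Lemma \ref{lem:points}. We have natural maps
\[
A=\Pi M(A)\to(\Pi M(A))^\sharp,\qquad C\xrightarrow{u}M\Pi(C)\to M((\Pi C)^\sharp).
\]
The first is a stalkwise equivalence in $\K$. For $C=M(A)$, the second is the image of the first under $M$. Now apply Lemmas \ref{lem:formal} and \ref{lem:sharp}.
\end{proof}

There is a variant for the category $\C$ of Theorem \ref{thm4}(2). A flat coalgebra $C$ lies in $\C$ exactly when $G$ acts trivially on $(\Pi C)_\eta$. Then $G_p$ acts trivially on $(\Pi C)_p$, because $s_p$ is onto. So $\Pi$ and $M$ restrict to functors between $\C$ and the surjective arithmetic sets with trivial actions. The proofs above now show that Theorem \ref{thm:embedding} holds for $\C$, if $\T$, $\E$ and $\K$ are defined with trivial groups in place of $G$, $D_p$ and $I_p$.

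\subsection{Arbitrary fields}\label{sec:fields}

\begin{proof}[Proof of Theorem \ref{thm5}]
We identify $G$ with the automorphism group of $\overline\F$ over $\F$. For an $\F$-coalgebra $C$ and a discrete $G$-set $A$, put
\[
\Pi C=\Pt(C\otimes\overline\F),\qquad M(A)=\F^{\mathrm{sep}}[A]^G.
\]
By Galois descent, $M(A)\otimes\overline\F=\overline\F[A]$. Hence $\Pi M(A)=A$, and clearly $M(\delta X)=\F[X]$.

Every $x\in C$ lies in a finite-dimensional subcoalgebra $D$. The idempotents of $D^*\otimes\overline\F$ lie in $D^*\otimes\F^{\mathrm{sep}}$: in characteristic $p$, an idempotent is its own $p^n$-th power for all $n$. So $e_g(x)\in\F^{\mathrm{sep}}$ for all points $g$. The $G$-equivariant map \eqref{eq:r} thus restricts to a natural map of coalgebras $u\colon C\to M\Pi(C)$, which is the identity on $M(A)$.

By Lemma \ref{lem:points}, $\Pi$ preserves weak equivalences in all three cases. Extension of scalars to $\overline\F$ shows that $M$ sends categorical $\F$-equivalences to $\Om$-quasi-isomorphisms and $\F$-homology equivalences to quasi-isomorphisms. So Lemma \ref{lem:formal} applies in these two cases. For $\pi_1$-$\F$-equivalences, we restrict $M$ to Kan complexes and compose $\Pi$ with a functorial reduced Kan replacement, exactly as in the proof of Theorem \ref{thm:embedding}. This does not change the localization, and by Theorem \ref{thm:detect} it changes $\F[X]$ only by an $\Omh$-quasi-isomorphism.

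In each case we obtain natural equivalences
\[
\Map(\F[X],\F[Y])\simeq\Map(\delta X,\delta Y)\simeq\Map(X,(\delta Y)^{hG}),
\]
compatible with the maps from $\Map(X,Y)$. Here $(-)^{hG}$ is the derived right adjoint of $\delta$ for the model structures of \cite[Remark 8.3.3]{RR}. The Yoneda lemma identifies the derived units.
\end{proof}

\section{Mapping spaces}\label{sec:maps}

Theorem \ref{thm:embedding} reduces Theorems \ref{thm3} and \ref{thm4} to a computation with the constant objects $cY$. In this section we construct a local replacement of $cY$ and determine its global sections.

\subsection{Rationalization of $G$-spaces}
For a profinite group $G$, let $\Sp(G)$ be the $\infty$-topos presented by simplicial discrete $G$-sets and underlying weak homotopy equivalences. For $U\subseteq G$ open, put $B^{hU}=\Map(G/U,B)$. The underlying space of $B$ is $\colim_UB^{hU}$.

The pointed connected objects of $\Sp(G)$ form a presentable $\infty$-category. Its underlying $\pi_1$-$\Q$-equivalences are the maps inverted by a colimit-preserving functor to another presentable $\infty$-category. Hence they are the equivalences of a localization \cite[5.5.4.15--16]{Lu}, which we denote by $B\to B_\Q$.

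\begin{lemma}\label{lem:rational}
On underlying spaces, $B\to B_\Q$ is the fiberwise rationalization. Moreover, $\pi_n((B_\Q)^{hU})=(\pi_nB_\Q)^U$ for all $n\geq1$ and all open $U$.
\end{lemma}

\begin{proof}
For $n\geq2$, a map of nonzero degree on $S^n$ induces a $\pi_1$-$\Q$-equivalence of $(G/U)_+\wedge S^n$. So $\pi_n((B_\Q)^{hU})$ is a rational vector space. The same then holds for the colimit $\pi_nB_\Q$, which proves the first claim.

For $U'$ open and normal in $U$, we have $(B_\Q)^{hU}=((B_\Q)^{hU'})^{h(U/U')}$. A finite group has no higher cohomology with coefficients in a rational representation. Induction along the Postnikov tower of the base point component of $(B_\Q)^{hU'}$ therefore gives
\[
\pi_n((B_\Q)^{hU})=\pi_n((B_\Q)^{hU'})^{U/U'}\qquad(n\geq1).
\]
Now pass to the colimit over $U'$.
\end{proof}

\subsection{The homotopy fixed points of $\Zh$}
For a pointed connected space $Y$, put
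\[
\Psi(Y)=Y_\Q\times_{(Y_\Q)^{S^1}}Y^{S^1},
\]
where $Y_\Q$ maps to its free loop space by constant loops. Evaluation at the base point of $S^1$ gives a map $\Psi(Y)\to Y$ with fiber $\Omega T(Y)$, and the constant loops give a section.

\begin{proposition}\label{prop:Zhat}
There is a natural equivalence $(Y^{h\Zh})^\circ\simeq\Psi(Y)^\circ$ under $Y$. Thus, for $n\geq1$, the group $\pi_n(Y^{h\Zh})$ is a split extension of $\pi_nY$ by the group $\pi_{n+1}T(Y)$ described in \eqref{eq:T}.
\end{proposition}

\begin{proof}
For a space $S$, let $q(S)\in\Sp(\Zh)$ represent the functor $B\mapsto\Map(B_{h\Z},S)$, where $B_{h\Z}$ denotes the homotopy orbits of the underlying space under $\Z\subset\Zh$. Then $q(S)^{h(n\Zh)}=\Map(\mathbb R/n\Z,S)$, and there is a natural map $\delta S\to q(S)$. Consider the induced map
\[
\delta Y\to\delta(Y_\Q)\times_{q(Y_\Q)}q(Y).
\]
On underlying spaces, evaluation at $0\in\mathbb R/n\Z$ is a retraction of this map. Its fiber is the colimit of copies of $\Omega T(Y)$, indexed by the positive integers under divisibility, along the power maps. This colimit is contractible, because the homotopy groups of $T(Y)$ are torsion. So the displayed map is an equivalence. Now take homotopy fixed points, and use that $((\delta Y_\Q)^{h\Zh})^\circ\simeq Y_\Q$ by Lemma \ref{lem:rational}.
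\end{proof}

\subsection{A local replacement of $cY$}
We treat two situations at once, with the help of a discrete group $H$.
\begin{itemize}
\item For Theorem \ref{thm3}, we have $R=\Z$. We put $H=\Z$ and let it act on each stalk functor $A\mapsto A_p$ through the Frobenius element of $G_p=\Zh$.
\item For Theorem \ref{thm4}, all groups $G_p$ are trivial, by Example \ref{ex:ring} and the end of Subsection \ref{sec:embedding}. We let $H$ be trivial.
\end{itemize}
In both situations $(-)^{hH}$ is a finite limit, so it commutes with stalks.

We use connected covers and covering spaces in $\T_*$; both are formed stalkwise. The connected cover $B^\circ$ of a pointed object satisfies $\Map_*(A,B^\circ)=\Map_*(A,B)$ for connected $A$. If $N$ is connected and $\Lambda\subseteq\pi_1N$ is a subsheaf of groups, put
\[
N\langle\Lambda\rangle=N\times_{K(\pi_1N,1)}K(\Lambda,1).
\]
For connected $A$, the space $\Map_*(A,N\langle\Lambda\rangle)$ consists of those components of $\Map_*(A,N)$ for which $\pi_1A$ maps into $\Lambda$. Maps in $\W_\pi$ are isomorphisms on $\pi_1$. So among pointed connected objects, the $\W_\pi$-local ones are closed under coverings, as well as under connected covers of limits.

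The functor $A\mapsto A_\eta$ from $\T$ to $\Sp(G)$ has a right adjoint $i_*$, which puts a point at every $p$. For pointed connected $A$, let $\lambda A=i_*((A_\eta)_\Q)$. This object is $\W_\pi$-local, it receives a natural map from $A$, and $\Gamma(\lambda A)=((A_\eta)_\Q)^{hG}$.

Fix a pointed connected space $Y$, and put $\pi=\pi_1Y$. Let $J\in\T_*$ represent the functor
\[
A\mapsto\prod_p\Map_*(A_p,Y^\wedge_p).
\]
Writing $J(U)=\Map(h_U,J)$, we find from \eqref{eq:stalks} that
\begin{equation}\label{eq:J}
J(U)=\prod_p(Y^\wedge_p)^{I_p\backslash G/U},\qquad J_\eta=\colim_UJ(U),\qquad J_p=\colim_V\,(Y^\wedge_p)^{G_p/V}.
\end{equation}
So $J$ is connected, and it is $\W_\pi$-local by definition. The group $H$ acts on $J$, and the natural map $cY\to J$ is equivariant for the trivial action on $cY$. We define
\[
N=\big(\lambda(cY)\times_{(\lambda J)^{hH}}J^{hH}\big)^\circ.
\]
This is a $\W_\pi$-local object under $cY$.

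\begin{lemma}\label{lem:sections}
As a space under $Y$, $\Gamma(N)^\circ$ is naturally equivalent to $Y$ if $H$ is trivial, and to $\Psi(Y)^\circ$ if $H=\Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:J}, $\Gamma(J)=\widehat Y$, with the trivial $H$-action. An element of $\pi_nJ_\eta$ is a family of functions $I_p\backslash G\to\pi_nY^\wedge_p$ that are right invariant under a common open subgroup, and $G$ acts by right translation. So the invariants are the families of constant functions: $(\pi_nJ_\eta)^G=\pi_n\widehat Y$. Taking invariants of a discrete $G$-module commutes with $-\otimes\Q$. Hence Lemma \ref{lem:rational} shows that $\widehat Y\to\Gamma(\lambda J)^\circ$ is a fiberwise rationalization. It shows the same for $Y\to\Gamma(\lambda cY)^\circ$.

By the universal property of fiberwise rationalization, the $H$-equivariant map $\Gamma(\lambda cY)^\circ\to\Gamma(\lambda J)^\circ$ is thus $Y_\Q\to\widehat Y_\Q$ with trivial actions. Therefore
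\begin{equation}\label{eq:sections}
\Gamma(N)^\circ\simeq\big(Y_\Q\times_{(\widehat Y_\Q)^{BH}}\widehat Y^{BH}\big)^\circ.
\end{equation}
Applying $(-)^{BH}$ to the pullback of Theorem \ref{thm:fracture}, and pasting pullbacks, identifies this with $\big(Y_\Q\times_{(Y_\Q)^{BH}}Y^{BH}\big)^\circ$.
\end{proof}

The map $cY\to N$ need not lie in $\W_\pi$, because the fundamental groups of the stalks can be too large. We correct this by passing to a covering.

\begin{lemma}\label{lem:stalks}
The map $c\pi\to\pi_1N$ is injective. If $N'=N\langle c\pi\rangle$, then $cY\to N'$ lies in $\W_\pi$.
\end{lemma}

\begin{proof}
Consider first the stalk at $p$, where $N_p=(J_p^{hH})^\circ$. If $H$ is trivial, this is $Y^\wedge_p$. If $H=\Z$, then \eqref{eq:J} gives
\[
J_p^{hH}=\colim_n\Map(\mathbb R/n\Z,Y^\wedge_p).
\]
Evaluation at $0$ retracts this space onto $Y^\wedge_p$. The fiber is the colimit of copies of $\Omega Y^\wedge_p$ along the power maps, so its $k$-th homotopy group is $\pi_{k+1}(Y^\wedge_p)\otimes\Q$ for $k\geq1$. Hence $Y^\wedge_p\to N_p$ is injective on all homotopy groups, with rational cokernels in degrees at least $2$. The fiber of the map of universal covers is then connected, nilpotent and rational, so it is $\F_p$-acyclic. By the Serre spectral sequence, $Y\to N'_p$ is a $\pi_1$-$\F_p$-equivalence.

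At $\eta$, the composite $Y\to N_\eta\to Y_\Q$ is the fiberwise rationalization, so $\pi\to\pi_1N_\eta$ is injective. The fiber of $N_\eta\to Y_\Q$ is a union of components of $T(J_\eta)^{hH}$. For $k\geq1$, the $k$-th homotopy group of the latter is an extension of a subgroup of $\pi_kT(J_\eta)$ by a quotient of $\pi_{k+1}T(J_\eta)$, so it is torsion. Hence $Y\to N_\eta$ is an isomorphism on $\pi_k\otimes\Q$ for $k\geq2$, and $Y\to N'_\eta$ is a $\pi_1$-$\Q$-equivalence.
\end{proof}

The next lemma says that constant objects do not see the difference between $N$ and $N'$. Its proof uses the existence of number fields with large residue degrees.

\begin{lemma}\label{lem:cover}
For every pointed connected space $X$, the map $\Map_*(cX,N')\to\Map_*(cX,N)$ is an equivalence.
\end{lemma}

\begin{proof}
Every pointed map $cX\to N$ factors through $c\Gamma(N)^\circ$, and the maps $s_p$ preserve the subgroup $\pi$. So it suffices to show that $\pi_1\Gamma(N)\to\pi_1N_\eta$ has image in $\pi$. For trivial $H$ this follows from Lemma \ref{lem:sections}. Assume that $R=\Z$ and $H=\Z$.

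Put $T=T(\widehat Y)$. By Theorem \ref{thm:fracture}, evaluation maps the pullback in \eqref{eq:sections} to $Y$, with a section and with fiber $\Omega T$. So $\pi_1\Gamma(N)$ is generated by the images of $\pi$ and of $\pi_2T$. On fibers over $Y_\Q$, the map to the stalk at $\eta$ is $T^{S^1}\to T(J_\eta)^{h\Z}$. Therefore $\pi_2T\to\pi_1N_\eta$ factors through the coinvariants $(\pi_2T(J_\eta))_\Z$, and hence through $(\pi_2T(J(U)))_\Z$ for every open $U$.

The group $\pi_2T$ is torsion. It thus suffices to kill an element $t$ of prime power order $p^k$ in these coinvariants for one $U$. The factors of $J(U)$ at primes other than $p$ have uniquely $p$-divisible higher homotopy groups, and so does their product. By \eqref{eq:T}, the $p$-primary part of $\pi_2T(J(U))$ is therefore the group of functions from the finite set $I_p\backslash G/U$ to the $p$-primary part of $\pi_2T$. The element $t$ maps to the constant function. A function vanishes in the coinvariants exactly when its sum over each Frobenius orbit is zero.

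Let $m=p^{p^k}-1$ and $U=\Gal(\overline\Q/\Q(\zeta_m))$. Then $I_p\backslash G/U=(\Z/m)^\times$, and Frobenius acts as multiplication by $p$. All orbits have length $p^k$, so the sums in question are $p^kt=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm3} and \ref{thm4}}\label{sec:main}
Let $X$ and $Y$ be reduced Kan complexes. Then $cX$ and $cY$ lie in $\K$, and $M$ sends them to $R[X]$ and $R[Y]$.

\begin{proof}[Proof for $\Om$- and $\Omh$-quasi-isomorphisms]
The object $N'$ is $\W_\pi$-local. It is admissible because $\pi_1N'=c\pi$. We obtain natural equivalences
\begin{align*}
\Map(R[X],R[Y])&\simeq\Map_{\E[\W_\pi^{-1}]}(cX,cY)&&\text{(Theorem \ref{thm:embedding})}\\
&\simeq\Map_*(cX,N')&&\text{(Lemmas \ref{lem:stalks} and \ref{lem:local})}\\
&\simeq\Map_*(X,\Gamma(N)^\circ)&&\text{(Lemma \ref{lem:cover}).}
\end{align*}
Since $R[-]=M\circ c$, the map induced by $R[-]$ corresponds to composition with $Y\to\Gamma(N)^\circ$. In the situations of Theorem \ref{thm4}, this map is an equivalence by Lemma \ref{lem:sections}. In the situation of Theorem \ref{thm3}, it is $Y\to(Y^{h\Zh})^\circ$ by Lemma \ref{lem:sections} and Proposition \ref{prop:Zhat}.
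\end{proof}

\begin{proof}[Proof for quasi-isomorphisms]
Assume that $Y$ is simply connected. We first show that $N$ is $\W_h$-local. The object $J$ is $\W_h$-local, because $Y^\wedge_p$ is now local for $\F_p$-homology. For $\lambda(cY)$ and $\lambda J$, we need that a simply connected object $B=B_\Q$ of $\Sp(G)_*$ is local for underlying $\Q$-homology equivalences.

This holds for $K(V,n)$ when $V$ is a discrete rational $G$-module, since maps from $A$ into it depend only on $\Q[A]$ in the derived category of such modules. The Postnikov tower of $B$ consists of principal fibrations with fibers of this form, so every $\tau_{\leq n}B$ is local. By Lemma \ref{lem:rational}, applied to $B$ and to its truncations, the map $B\to\lim_n\tau_{\leq n}B$ is an isomorphism on $\pi_k((-)^{hU})$ for all $k\geq1$ and all $U$. So $B$ is the connected cover of this limit, and it is local too.

The object $N$ may fail to be admissible. By the proof of Lemma \ref{lem:stalks}, $\pi_1N_\eta$ is a solvable torsion group, while each $\pi_1N_p$ is torsion-free. So there is a subsheaf $\Lambda\subseteq\pi_1N$ with $\Lambda_\eta=\pi_1N_\eta$ and all $\Lambda_p$ trivial. The covering $N''=N\langle\Lambda\rangle$ is admissible. For admissible $A$, every homomorphism $\pi_1A\to\pi_1N$ has image in $\Lambda$. Hence $\Map_*(A,N'')=\Map_*(A,N)$, and $N''$ is a $\W_h$-local object of $\E$.

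Finally, $cY\to N''$ lies in $\W_h$. At $p$ this follows from $N''_p=N'_p$. At $\eta$ we have $N''_\eta=N_\eta$, whose universal cover is $N'_\eta$. The group $\pi_1N_\eta$ is locally finite, so
\[
H_*(Y;\Q)\cong H_*(N'_\eta;\Q)\to H_*(N_\eta;\Q)
\]
is onto. It is injective because its composite with the map to $H_*(Y_\Q;\Q)$ is an isomorphism. Theorem \ref{thm:embedding} and Lemma \ref{lem:local} now give
\[
\Map(R[X],R[Y])\simeq\Map_*(cX,N'')\simeq\Map_*(X,\Gamma(N)^\circ),
\]
and we conclude as before.
\end{proof}

\end{document}
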